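\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Fourier's Law in the Hydrodynamic Limit for an\\ Anharmonic Chain with Conservative Noise}
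\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pinned chain of anharmonic oscillators is perturbed by a noise that acts only on the momenta and conserves energy. We prove that under diffusive scaling its energy profile converges to the solution of the nonlinear heat equation, with conductivity given by the Green--Kubo formula. No smallness or largeness condition is placed on the noise or the anharmonicity, and the initial state may be far from equilibrium. The potentials are convex with bounded second derivatives, and the coupling force grows sublinearly. The system is non-gradient and non-reversible, and it violates the sector condition. The main step is a Liouville theorem: the first order correction to local equilibrium is determined by the temperature gradient.
\end{abstract}

\section{Introduction and Notation}
We study $N$ oscillators on the ring $\ZZ/N\ZZ$, with positions $q_x\in\RR$, momenta $p_x\in\RR$ and energy
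\[
H=\sum_x e_x,\qquad e_x\doteq\tfrac12p_x^2+W(q_x)+V(q_x-q_{x-1}).
\]
They evolve by the Stratonovich equations
\begin{equation}\label{sde}
dq_x=N^2p_x\,dt,\qquad dp_x=-N^2\partial_{q_x}H\,dt+N\sqrt{2\gamma}\,\bigl(p_{x+1}\circ dB_x-p_{x-1}\circ dB_{x-1}\bigr),
\end{equation}
where the $B_x$ are independent Brownian motions and $\gamma>0$ is arbitrary. The generator is $N^2\cL$, where $\cL=A+\gamma S$ and
\[
A=\sum_xX_x,\quad X_x=p_x\partial_{q_x}-(\partial_{q_x}H)\partial_{p_x},\qquad
S=\sum_xY_x^2,\quad Y_x=p_{x+1}\partial_{p_x}-p_x\partial_{p_{x+1}}.
\]
Thus Newton's equations are perturbed by random rotations of neighboring momenta, and $H$ is conserved. The potentials are smooth, their derivatives of each order at least two are bounded, and
\begin{gather}
V(0)=V'(0)=W(0)=W'(0)=0,\qquad V''\ge0,\qquad W''\ge c_0>0,\label{convex}\\
V'(r)=o(|r|)\quad\text{as }|r|\to\infty.\label{sublin}
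\end{gather}
Examples are $V(r)=b\log\cosh r$ and $V(r)=b((1+r^2)^s-1)$ with $\frac12\le s<1$, for any $b>0$. Our aim is to identify the limit of the energy profile
\[
\rho^N_t(du)\doteq\frac1N\sum_xe_x(t)\,\delta_{x/N}(du),\qquad u\in\TT=\RR/\ZZ .
\]

For reversible nearest neighbor diffusions of Ginzburg--Landau type, the hydrodynamic limit is due to Guo, Papanicolaou and Varadhan \cite{GPV}, and the large deviation principle to Donsker and Varadhan \cite{DV}. Banerjee, Budhiraja and Perlmutter \cite{BBP} reduced the second result to the arguments that prove the first. They proposed non-reversible systems and non-equilibrium initial states as the next targets. Oscillator chains are the standard non-reversible model of heat conduction \cite{BLR}, and for anharmonic chains the law of large numbers itself has been missing.

For harmonic chains with conservative noise, Fourier's law and the diffusive limit were obtained in \cite{BO05,Be,Si,KOS}. These proofs use an explicit decomposition of the current that exists because the forces are linear. For anharmonic chains the closest results known to us are the following. Bernardin and Olla \cite{BO11} proved convergence of the Green--Kubo formula for a noise that flips velocities. Liverani and Olla \cite{LO} derived an autonomous evolution of the energies in a weak coupling limit. Olla and Sasada \cite{OS} proved that \emph{equilibrium} energy fluctuations follow the linearized heat equation, for a noise that also moves the positions. To our knowledge the nonlinear heat equation has not been derived for an anharmonic chain of this kind.

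The obstacle is that the current is not a gradient. The non-gradient method of Varadhan and Quastel \cite{Va,Qu} extends to non-reversible dynamics under a sector condition \cite{Xu,OS}, which bounds $A$ by the Dirichlet form of $S$. Here that condition is false, since the Dirichlet form vanishes on all functions of the positions.

We replace Varadhan's characterization of closed forms by a uniqueness theorem for stationary solutions of the linearized forward equation (Theorem \ref{liouville}). Its proof has two parts. First, a solution with no temperature gradient has, on $n$ sites, a potential $F$ of norm $o(n^{3/2})$. This uses the hypocoercivity ideas of \cite{DMS,AAMN}, on energy shells and with constants independent of the dimension. Second, we prove a Caccioppoli inequality. For reversible particle systems such inequalities were found in \cite{GGM,FGW}, with conditional expectations as cutoffs. Those do not control the derivatives in $A$, so we use resolvents of a Langevin operator whose rates grow exponentially in space. The commutator of this operator with $A$ is estimated in the spirit of \cite{DL,AF}. It pairs only the even and odd parts of $F$ under $p\mapsto-p$. The odd part has norm $O(n^{1/2})$, and this gain takes the place of the sector condition.

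\medskip
\noindent\emph{Notation.} A function of $\eta=(q_x,p_x)_{x\in\ZZ}$ is local if it depends on a finite set of coordinates, written $z$. Shifts are denoted by $\tau_x$, and configurations on the ring are extended periodically. Let $\cD$ be the linear span of the local functions that are smooth and compactly supported in $z$. Let $\cP$ be the space of smooth local functions $\phi$ with polynomially growing derivatives and $\phi(z)=o(|z|^2)$ at infinity. Relative entropy is denoted by $R(\cdot\|\cdot)$. Constants $c,C$ may change from line to line, but never depend on the size of the system. We put
\[
\iota_x\doteq p_{x+1}V'(q_{x+1}-q_x),\qquad j_x\doteq Y_x\iota_x=-p_xV'(q_{x+1}-q_x),
\]
so that
\begin{equation}\label{cont}
Ae_x=j_{x-1}-j_x,\qquad Se_x=p_{x+1}^2-2p_x^2+p_{x-1}^2,\qquad Y_x(p_xp_{x+1})=p_{x+1}^2-p_x^2 .
\end{equation}
Let $O^s_{xy}$ be the rotation by the angle $s$ in the $(p_x,p_y)$ plane, oriented so that $Y_x$ generates $O^s_{x,x+1}$. If $\phi$ has zero mean on each orbit of $O^s_{x,x+1}$, then
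\begin{equation}\label{Yinv}
Y_x^{-1}\phi\doteq\frac1{2\pi}\int_0^{2\pi}s\,\phi\circ O^s_{x,x+1}\,ds
\end{equation}
also has zero mean on each orbit and satisfies $Y_xY_x^{-1}\phi=\phi$. This operation preserves $\cP$.

\subsection{Gibbs Measures}
For $T>0$ the probability measure $\nu_{N,T}\propto e^{-H/T}dq\,dp$ is invariant, and each $X_x$ and $Y_x$ is antisymmetric in $L^2(\nu_{N,T})$. We use the following standard consequences of \eqref{convex}.

The measures $\nu_{N,T}$ satisfy a Poincar\'e inequality uniformly in $N$ \cite{BL}, and $\nu_{N,T}(q_0^2)\le T/c_0$. They converge locally, with all moments, to a mixing measure $\mu_T$ whose finite dimensional marginals have smooth, uniformly log-concave densities. Under $\mu_T$ the momenta are i.i.d.\ $N(0,T)$ and independent of $q$. The law of $q$ is the only shift invariant law with finite second moments under which
\begin{equation}\label{ibp}
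T\partial_{q_x}\phi-\phi\,\partial_{q_x}H\quad\text{has mean zero for all $x$ and all }\phi=\phi(q)\in\cD .
\end{equation}
The mean energy $\epsilon(T)\doteq\mu_T(e_0)$ is continuous and strictly increasing, and $T/2\le\epsilon(T)\le CT$.

\subsection{Thermal Conductivity}
Run the chain with generator $\cL$ from $\nu_{N,T}$, and let $J=\sum_xj_x$. The Green--Kubo formula is
\begin{equation}\label{GK}
\kappa(T)\doteq\gamma+\lim_{N\to\infty,\ \lambda\downarrow0}\ \frac1{NT^2}\int_0^\infty e^{-\lambda t}\,\EE[J(0)J(t)]\,dt .
\end{equation}
The term $\gamma$ is the direct contribution of the noise. We will show that the limit exists and is nonnegative and bounded. It is then measurable in $T$. Define
\[
\Phi(e)\doteq\int_0^{\epsilon^{-1}(e)}\kappa(T)\,dT\quad(e>0),\qquad\Phi(e)\doteq e\quad(e\le0).
\]
The heat equation $\partial_t\epsilon(T)=\partial_u(\kappa(T)\partial_uT)$ takes the form
\begin{equation}\label{pde}
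\partial_t\bar e=\partial_u^2\Phi(\bar e),\qquad\bar e(0)=\rho_0 .
\end{equation}
Fix a time horizon $t_*$. The function $\Phi$ is continuous and increasing, with $c|e|\le|\Phi(e)|\le C|e|$. Every finite measure $\rho_0$ on $\TT$ belongs to $H^{-1}(\TT)$. By the theory of monotone operators \cite[Chapter 2]{Li}, \eqref{pde} therefore has a unique distributional solution in $L^2([0,t_*]\times\TT)\cap C([0,t_*]:H^{-1})$.

\subsection{Statement of the Main Result}
\begin{thm}\label{main}
Assume \eqref{convex} and \eqref{sublin}, and let $\gamma>0$.
\begin{enumerate}
\item[(a)] For every $T>0$ the limit in \eqref{GK} exists, however $N$ and $\lambda$ are coupled, and $\gamma\le\kappa(T)\le\gamma+C/\gamma$ with $C$ depending only on $V$ and $W$. If $V\not\equiv0$, then $\kappa(T)>\gamma$.
\item[(b)] Suppose that the initial laws $P_N$ of \eqref{sde} satisfy $R(P_N\|\nu_{N,1})\le CN$, and that $\rho^N_0$ converges weakly in probability to a deterministic finite measure $\rho_0$. Let $\bar e$ solve \eqref{pde}. Then for every $t\in[0,t_*]$ and $G\in C^\infty(\TT)$,
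\[
\frac1N\sum_xG(x/N)\,e_x(t)\longrightarrow\la\bar e(t),G\ra\qquad\text{in probability.}
\]
\end{enumerate}
\end{thm}

\begin{rem}
Local Gibbs states with any continuous positive temperature profile satisfy the hypotheses of (b), but local equilibrium is not required at time zero. Condition \eqref{sublin} is used only in Section \ref{sec:limit}, to make $\iota_x^2$ uniformly integrable. It controls large energies, as the restriction on the kinetic energy does in \cite{OVY}. Part (a) and Theorem \ref{liouville} hold without it. We do not treat quartic potentials, unpinned chains or pure velocity flips, and we do not prove a large deviation principle.
\end{rem}

\noindent\emph{Organization.} Section \ref{sec:main} deduces Theorem \ref{main} from four intermediate results. The central one, Theorem \ref{liouville}, is proved in Section \ref{sec:liou}. Section \ref{sec:GK} identifies the conductivity, Section \ref{sec:limit} characterizes subsequential limits of the chain, and Section \ref{sec:ent} proves the a priori bounds.

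\section{Proof of Theorem \ref{main}}\label{sec:main}
Near a point where the temperature is $T$, the law of the chain should look like $(1+F/N)\mu_T$, with $\cL^*F=0$. The function $F$ is only formal, but its derivatives $\om_x=Y_xF$ are controlled by the entropy production. This suggests the following definition, in which $\la\cdot,\cdot\ra$ is the inner product of $L^2(\mu_T)$.

A \emph{harmonic form} at temperature $T$ is a sequence $\om_x=\tau_x\om_0$, with $\om_0\in L^2(\mu_T)$, such that
\begin{equation}\label{harm}
\sum_x\la\om_x,\phi_x\ra=0\qquad\text{whenever}\qquad\sum_xY_x\phi_x=\cL g
\end{equation}
for some $g\in\cD$ and finitely many $\phi_x\in\cP$. Its \emph{temperature gradient} and its \emph{current} are
\[
\fg(\om)\doteq-\la\om_0,p_0p_1\ra,\qquad\fj(\om)\doteq-\la\om_0,\iota_0\ra .
\]
Formally these equal $\la F,p_1^2-p_0^2\ra$ and $\la F,j_0\ra$.

\begin{thm}\label{liouville}
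A harmonic form with $\fg(\om)=0$ is zero.
\end{thm}

\begin{proposition}\label{linear}
Theorem \ref{main}(a) holds, and every harmonic form at temperature $T$ satisfies $\fj(\om)=-(\kappa(T)-\gamma)\,\fg(\om)$.
\end{proposition}

Now let $P_N$ be as in Theorem \ref{main}(b), and fix $C_0>\rho_0(\TT)$. The event $\{H\le C_0N\}$ has probability tending to one, and conditioning on it keeps the entropy of order $N$. We therefore assume that $H\le C_0N$ almost surely. Unless indicated otherwise, time integrals are over $[0,t_*]$.

\begin{lemma}\label{apriori}
For all functions $\phi_x(t,\eta)$ that are smooth in $\eta$, and locally bounded together with their $\eta$-derivatives,
\begin{equation}\label{dir}
\Big|\EE\int N\sum_xY_x\phi_x\,dt\Big|\le C\Big(N\,\EE\int\sum_x\phi_x^2\,dt\Big)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{mom}
\EE\int\sum_x(p_x^4+q_x^4)\,dt\le CN .
\end{equation}
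\end{lemma}

Let $\fm_N(dt,d\rho,du,d\eta)$ be $dt$ times the law of $(\rho^N_t,x/N,\tau_x\eta(t))$, where $x$ is a uniformly chosen site. By a \emph{test function} we mean a finite sum of functions
\[
\Psi(t,\rho,u)=b(t)\,\Psi_0(\la\rho,G_1\ra,\dots,\la\rho,G_k\ra,u),
\]
with $b$ bounded and measurable and $\Psi_0,G_i$ smooth.

\begin{thm}\label{limit}
Every subsequence of $\fm_N$ has a further subsequence along which the following hold.
\begin{enumerate}
\item[(i)] $\fm_N$ converges weakly to $\fm=dt\,Q_t(d\rho)\,du\,\mu_{T(u)}(d\eta)$. Here $\rho(du)=e(u)du$ and $T(u)=\epsilon^{-1}(e(u))>0$ almost everywhere, and $\int e^2d\fm<\infty$.
\item[(ii)] For almost every $(t,\rho)$ the function $T$ is absolutely continuous, and $\partial_uT\in L^1(\fm)$.
\item[(iii)] For every test function $\Psi$,
\[
\EE\int\sum_x\Psi(t,\rho^N_t,x/N)\,j_x\,dt\longrightarrow-\int\Psi\,(\kappa(T)-\gamma)\,\partial_uT\,d\fm .
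\]
\end{enumerate}
\end{thm}

\subsection{Completing the Proof of Theorem \ref{main}}
Part (a) is contained in Proposition \ref{linear}. For (b), let $\nabla_N$ and $\Delta_N$ be the difference quotients of mesh $1/N$. By \eqref{cont},
\begin{equation}\label{macro}
\begin{aligned}
N^2\cL\la\rho^N,G\ra&=\sum_x\nabla_NG(\tfrac xN)\,j_x+\frac\gamma N\sum_x\Delta_NG(\tfrac xN)\,p_x^2,\\
Y_x\la\rho^N,G\ra&=-N^{-2}\,\nabla_NG(\tfrac xN)\,p_xp_{x+1}.
\end{aligned}
\end{equation}
Let $\mathsf P_M$ be the projection on the Fourier modes $0<|k|\le M$, and put
\[
\Xi_M(t,\rho)\doteq\big\|(-\partial_u^2)^{-1/2}\mathsf P_M(\rho-\bar e(t))\big\|^2_{L^2(\TT)} .
\]
Its derivative in $\rho$ is $G=2(-\partial_u^2)^{-1}\mathsf P_M(\rho-\bar e(t))$, which is a test function. Apply It\^o's formula to $\Xi_M(t,\rho^N_t)$. By \eqref{macro} and \eqref{mom}, the second order term has expectation $O(1/N)$.

Pass to a subsequence as in Theorem \ref{limit}. By Taylor's formula and part (iii), we may replace $\nabla_NG$ by $\partial_uG$. By \eqref{mom}, $p_0^2$ is uniformly integrable under $\fm_N$. The chain rule gives $\kappa(T)\partial_uT=\partial_u\Phi(e)$. The two drift terms in \eqref{macro} therefore converge together to the integral of $\Phi(e)\,\partial_u^2G$. Using \eqref{pde} for $\partial_t\Xi_M$, we obtain
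\[
\lim_N\EE\,\Xi_M(t,\rho^N_t)=-2\int_0^t\!\!\int\big\la\mathsf P_M(e-\bar e(s)),\,\Phi(e)-\Phi(\bar e(s))\big\ra_{L^2(\TT)}\,Q_s(d\rho)\,ds .
\]
Both $e$ and $\bar e$ are square integrable and $\Phi$ is increasing, so the right side has a nonpositive limit as $M\to\infty$. The left side is nonnegative and nondecreasing in $M$. Hence it vanishes for every $M$.

The subsequence was arbitrary, so each nonzero Fourier mode of $\rho^N_t$ converges in probability to that of $\bar e(t)$. The zero mode is conserved, and all modes are bounded by $C_0$. This proves (b). \qed

\section{Proof of Theorem \ref{liouville}}\label{sec:liou}
Fix $T$, and write $\mu=\mu_T$ and $\|\cdot\|$ for the norm of $L^2(\mu)$. Constants in this section may depend on $T$ and $\gamma$. Let $\om$ be harmonic, with $\fg(\om)=0$ and $\|\om_0\|\le1$.

Let $\cV$ be the space of functions $\cL g+\sum_xY_x\phi_x$, with $g\in\cD$ and finitely many $\phi_x\in\cP$. Condition \eqref{harm} says exactly that
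\[
\ell\Big(\cL g+\sum_xY_x\phi_x\Big)\doteq-\sum_x\la\om_x,\phi_x\ra
\]
is a well defined linear functional on $\cV$. For $g\in\cD$ we have $Y_xg\in\cP$. Hence $Ag\in\cV$ and
\begin{equation}\label{ellA}
\ell(Ag)=\gamma\sum_x\la\om_x,Y_xg\ra .
\end{equation}

\subsection{Dependence on the Momenta}
For an interval $\Lambda$ of $n\ge2$ sites, let $\Pi$ denote averaging over all rotations of $(p_x)_{x\in\Lambda}$.

\begin{lemma}\label{momenta}
Let $\phi\in\cP$.
\begin{enumerate}
\item[(a)] If $\phi$ is odd in one of the momenta, then $\phi\in\cV$ and $|\ell(\phi)|\le\pi\|\phi\|$.
\item[(b)] We have $\phi-\Pi\phi\in\cV$ and $|\ell(\phi-\Pi\phi)|\le M_n\|\phi\|$, where $M_n=o(n^{3/2})$ does not depend on $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{Yinv}. We prove (b) in three steps.

\emph{Step 1: finite differences.} Let $O$ be an orthogonal map of two adjacent momenta. Then \eqref{Yinv} applies to $\phi\circ O^{-1}-\phi$, so there is $\om_O\in L^2(\mu)$, with $\|\om_O\|\le2\pi$, such that
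\begin{equation}\label{omO}
\ell(\phi\circ O^{-1}-\phi)=\la\om_O,\phi\ra,\qquad\phi\in\cP .
\end{equation}
Such maps generate all orthogonal maps of finitely many momenta. By telescoping, \eqref{omO} defines $\om_O$ for all of these, and
\begin{equation}\label{cocycle}
\om_{O'O}=\om_O+\om_{O'}\circ O .
\end{equation}

\emph{Step 2: long rotations.} We claim that
\begin{equation}\label{sub}
\sup_s\|\om_{O^s_{0y}}\|=o(y)\qquad\text{as }y\to\infty .
\end{equation}
Let $w$ be $\om_O$ for the exchange of $p_0$ and $p_1$, and let $f(v)=\mu(w\mid p_0=v)$. By \eqref{cocycle}, $w$ changes sign under this exchange, so $\mu(w\mid p_1=v)=-f(v)$.

Let $\sigma_y$ carry $p_0$ to the site $y$ by successive adjacent exchanges. Then $\om_{\sigma_y}=\sum_{x=0}^{y-1}(\tau_xw)\circ\sigma_x$. Suppose first that $w$ is bounded and local. For large $x$ the $x$th term equals $\tilde w(p_0,\tau_x\eta)$, where $\tilde w(v,\cdot)$ is a fixed local function with mean $f(v)$. The ergodic theorem gives $y^{-1}\om_{\sigma_y}\to f(p_0)$ in $L^2$. Each $\sigma_x$ preserves $\mu$, so this convergence extends to every $w\in L^2$ by approximation.

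Now $O^s_{0y}=\sigma_{y-1}^{-1}O^s_{y-1,y}\sigma_{y-1}$. Write $(p_0',p_y')$ for the rotated pair. By \eqref{cocycle},
\[
y^{-1}\om_{O^s_{0y}}=f(p_0)-f(p_0')+o(1)\quad\text{in $L^2$, uniformly in }s .
\]
Carrying $p_y$ to the site $1$ instead gives the same formula with $f(p_y')-f(p_y)$ on the right. Hence $f(v)+f(v')$ is a rotation invariant function of two independent $N(0,T)$ variables.

Expand $f$ in Hermite polynomials. Rotations preserve each degree, and $v^k+v'^k$ is invariant only for $k=0,2$. Since $f$ has mean zero, it is a multiple of $v^2-T$. Finally, approximating $p_0^2$ by bounded functions of $p_0$ in \eqref{omO} gives
\[
\la f(p_0),p_0^2\ra=-\la\om_0,Y_0^{-1}(p_1^2-p_0^2)\ra=\fg(\om)=0 .
\]
Thus $f=0$, which proves \eqref{sub}.

\emph{Step 3: averaging.} Let $F_1=-\int\om_O\,dO$, where $dO$ is the Haar measure on the rotations of $(p_x)_{x\in\Lambda}$. In Euler angles, $O$ is a product of a fixed number of adjacent rotations. We may therefore integrate the representation of $\phi\circ O^{-1}-\phi$ from Step 1. This gives $\phi-\Pi\phi\in\cV$ and $\ell(\phi-\Pi\phi)=\la F_1,\phi\ra$.

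By \eqref{cocycle}, $F_1\circ O-F_1=\om_O$, and so $\Pi F_1=0$. The spectral gap of Kac's walk \cite{Ja} states that
\[
\|F_1-\Pi F_1\|^2\le\frac Cn\sum_{x<y\text{ in }\Lambda}\int_0^{2\pi}\|F_1\circ O^s_{xy}-F_1\|^2\,ds .
\]
By \eqref{sub} and stationarity, the right side is $o(n^3)$.
\end{proof}

\subsection{Dependence on the Positions}
Let $m$ be large, and put $B=\{-m,\dots,m\}$, $\Lambda=\{-2m,\dots,2m\}$ and $n=4m+1$. In this subsection $q,p\in\RR^\Lambda$, and $a=(q_{-2m-1},q_{2m+1})$ denotes the boundary positions. Let $U(q,a)$ be the sum of those terms of the potential energy that involve $q$, minus the minimum of this sum over $q$. Set
\[
K=\tfrac12|p|^2,\qquad E=K+U,\qquad\theta=\frac{2K}n=\frac{2(E-U)}n .
\]
Writing $\nabla$ for the gradient in $q$, we have
\begin{equation}\label{Ubounds}
c_0\le\nabla^2U\le C,\qquad|\nabla\partial_aU|\le C,\qquad|\partial_aU|\le C\sqrt E .
\end{equation}
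The last bound holds because $\partial_aU$ vanishes at the minimizer of $U(\cdot,a)$.

A \emph{shell} is a level set of $(E,a)$ with $E>0$. Conditioned on a shell, $\mu$ is the microcanonical measure, under which $q$ has density proportional to $\theta^{n/2-1}$ on $\{U<E\}$.

Call a smooth function of $(q,p,a)$ \emph{radial} if it is invariant under rotations of $p$. By Whitney's theorem on even functions \cite{Wh}, it is a smooth function of $(q,E,a)$ up to the boundary $\theta=0$. For radial functions, $\nabla,\Delta,\partial_E,\partial_a$ refer to these variables, and $|\nabla^2\psi|$ is the Hilbert--Schmidt norm. Define
\[
\cG\doteq\theta\Delta-\nabla U\cdot\nabla .
\]

Fix cutoffs $\chi_1\in C_c^\infty(0,\infty)$ and $\chi_2\in C_c^\infty(\RR^2)$ with values in $[0,1]$, equal to $1$ near $\epsilon(T)$ and near $0$ respectively. Let $\chi=\chi_1(E/n)\chi_2(a/n)$. By the ergodic theorem, $\mu(\chi=1)\to1$. On the support of $\chi$,
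\begin{equation}\label{window}
\theta\le C,\qquad|p|+|\partial_aU|\le C\sqrt n .
\end{equation}

\begin{lemma}\label{elliptic}
Let $n$ be large. Let $k$ be radial, vanish off the support of $\chi$, and have zero mean on every shell. Then $\cG\psi=k$ has a radial solution that vanishes off the support of $\chi$ and satisfies
\begin{align}
\|\nabla\psi\|+\|\nabla^2\psi\|&\le C\|k/\theta\|,\label{ell1}\\
\|\theta^{1/2}\nabla\partial_E\psi\|&\le C(\|\partial_Ek\|+\|k/\theta\|),\label{ell2}\\
\|\theta^{1/2}\nabla\partial_a\psi\|&\le C(\|\partial_ak\|+\|k/\theta\|).\label{ell3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Existence.} Write $U_x=\partial_{q_x}U$. For $x,y\in\Lambda$ consider the vector fields
\[
Z_{xy}=p_y\partial_{q_x}-U_x\partial_{p_y},\qquad Y_{xy}=p_y\partial_{p_x}-p_x\partial_{p_y}
\]
in the variables $(q,p)$. They are tangent to the shells and preserve the microcanonical measure. Where $p\ne0$ they span the tangent space. Where $p=0$ we have $\nabla U\ne0$, and they span it together with the brackets $[Z_{xy},Z_{x'y}]=U_{x'}\partial_{q_x}-U_x\partial_{q_{x'}}$.

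Thus $\tilde\cG=n^{-1}\sum Z_{xy}^2+\sum Y_{xy}^2$ is a symmetric operator satisfying H\"ormander's condition on each shell, and the shells are compact and connected. By the subelliptic estimates \cite{Ho}, $\tilde\cG\psi=k$ has a unique smooth solution of mean zero on each shell.

Projection along rays from the minimizer of $E$ identifies the shells smoothly with a fixed sphere. The subelliptic estimates hold locally uniformly in $(E,a)$, so the inverse is locally uniformly bounded on every Sobolev space. Taking difference quotients in $(E,a)$ shows that $\psi$ is jointly smooth. Finally, $\tilde\cG$ commutes with rotations of $p$ and equals $\cG$ on radial functions. So $\psi$ is radial and $\cG\psi=k$.

\emph{Estimates.} We argue on a single shell, with $\|\cdot\|$ the norm on that shell, and then integrate over shells. For $\alpha>1$, the operator $\cG_\alpha=\theta\Delta+\alpha\nabla\theta\cdot\nabla$ is symmetric with respect to $\theta^{\alpha-1}dq$, and $\cG_{n/2}=\cG$. Let $f$ be smooth up to the boundary. Then
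\[
\partial_i\cG_\alpha f=\cG_\alpha\partial_if+\partial_i\theta\,\Delta f+\alpha\nabla\partial_i\theta\cdot\nabla f,\qquad
\operatorname{div}(\nabla^2f\,\nabla f-\Delta f\,\nabla f)=|\nabla^2f|^2-(\Delta f)^2 .
\]
With these identities, integration by parts gives the Bochner formula
\begin{equation}\label{bochner}
\int(\cG_\alpha f)^2\theta^{\alpha-1}dq=\int\Big[\frac{2\alpha}n\,\theta\,\nabla f\cdot\nabla^2U\,\nabla f+\theta^2\,\frac{\alpha|\nabla^2f|^2+(\Delta f)^2}{\alpha+1}\Big]\theta^{\alpha-1}dq .
\end{equation}
Taking $\alpha=n/2$ and then $\alpha=n/2-2$, we get
\begin{align}
\|\theta^{1/2}\nabla f\|&\le C\|\cG f\|,\label{b1}\\
\|\theta^{-1/2}\nabla\psi\|+\|\nabla^2\psi\|&\le C\|k/\theta\|+C\|\theta^{-1}\nabla\theta\cdot\nabla\psi\| .\label{b2}
\end{align}
To absorb the last term, put $\beta=n/2-2$ and integrate by parts:
\[
\beta\int\theta^{\beta-1}|\nabla\theta|^2f^2\,dq=-\int\theta^\beta\big(f^2\Delta\theta+2f\,\nabla\theta\cdot\nabla f\big)\,dq .
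\]
Since $|\Delta\theta|\le C$, the Cauchy--Schwarz inequality yields
\[
\|\theta^{-1}f\,\nabla\theta\|^2\le Cn^{-1}\big(\|\theta^{-1/2}f\|^2+\|\nabla f\|^2\big).
\]
Summing over $f=\partial_i\psi$ shows that the last term of \eqref{b2} is at most $Cn^{-1/2}$ times the left side. As $\theta\le C$, we obtain \eqref{ell1}.

Differentiating the equation in the parameters gives
\[
\cG\partial_E\psi=\partial_Ek-\tfrac2n\Delta\psi,\qquad
\cG\partial_a\psi=\partial_ak+\tfrac2n\,\partial_aU\,\Delta\psi+\nabla\partial_aU\cdot\nabla\psi .
\]
Since $|\Delta\psi|\le\sqrt n\,|\nabla^2\psi|$, the bounds \eqref{ell2} and \eqref{ell3} follow from \eqref{b1}, \eqref{ell1}, \eqref{Ubounds} and \eqref{window}.
\end{proof}

We now construct the potential. Let $\cF_B$ be generated by the $q_x$ with $|x|\le m+1$ and the $p_x$ with $|x|\le m$. Let $\cD_B$ be the space of smooth compactly supported functions of these variables. Put $A_B=\sum_{x\in B}X_x$, and let $\nabla^\partial$ be the gradient in the four variables $q_{\pm(m+1)},p_{\pm m}$. The symbol $\sum'$ denotes a sum over $-m\le x<m$.

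\begin{lemma}\label{potential}
There is an $\cF_B$-measurable function $F$ with $\|F\|=o(n^{3/2})$ such that, in the weak sense,
\begin{equation}\label{YF}
Y_xF=\hat\om_x\doteq\mu(\chi\om_x\mid\cF_B),\qquad-m\le x<m,
\end{equation}
and such that for all $g\in\cD_B$,
\begin{equation}\label{AF}
\Big|\la F,A_Bg\ra-\gamma\sum\nolimits'\la\hat\om_x,Y_xg\ra\Big|\le C\big(\|\nabla^\partial g\|+n^{-1/2}\|g\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cV_B$ be the space of functions $h=A_Bg+\sum'Y_x\phi_x$ with $g,\phi_x\in\cD_B$. We will represent the functional $h\mapsto\ell(\chi h)$ by a function $F$.

\emph{Step 1: the functional.} The cutoff $\chi$ is annihilated by $X_x$ for $x\in\Lambda$, and by $Y_x$ for $x,x+1\in\Lambda$. Hence $\chi Y_x\phi_x=Y_x(\chi\phi_x)$, and
\begin{equation}\label{l1}
\ell(\chi Y_x\phi_x)=-\la\hat\om_x,\phi_x\ra .
\end{equation}
Likewise,
\[
\chi A_Bg=A(\chi g)-\sum_{|x|=m+1}\chi\,p_x\partial_{q_x}g-\sum_{|x|=2m+1}g\,X_x\chi .
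\]
Each term in the two sums is odd in the corresponding $p_x$. By Lemma \ref{momenta}(a), $\chi A_Bg\in\cV$.

Apply \eqref{ellA} to $A(\chi g)$. Apart from the terms of $\sum'$, only the bonds leaving $B$ or $\Lambda$ contribute. All terms at the ends of $B$ have norm at most $C\|\nabla^\partial g\|$. At the ends of $\Lambda$, \eqref{window} bounds $|X_x\chi|$ and $|Y_x\chi|$ by $Cn^{-1/2}|p_{\pm(2m+1)}|$, and these two momenta are independent of $g$. Therefore
\begin{equation}\label{l2}
\Big|\ell(\chi A_Bg)-\gamma\sum\nolimits'\la\hat\om_x,Y_xg\ra\Big|\le C\big(\|\nabla^\partial g\|+n^{-1/2}\|g\|\big).
\end{equation}
By \eqref{l1}, \eqref{l2} and the Riesz representation theorem, it remains to show that
\begin{equation}\label{goal}
|\ell(\chi h)|\le C(M_n+\sqrt n)\,\|h\|,\qquad h\in\cV_B .
\end{equation}

\emph{Step 2: averaging over the momenta.} Let $k=\Pi(\chi h)=\chi\,\Pi h$. Lemma \ref{momenta}(b) gives $|\ell(\chi h-k)|\le M_n\|h\|$. The function $k$ has zero mean on each shell, because the vector fields that define $h$ preserve the microcanonical measure.

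Let $K'$ be the kinetic energy of the $2m$ sites in $\Lambda\setminus B$. It is independent of $h$, and $\|n/K'\|\le C$. Given $K$, the density of $(p_x)_{x\in B}$ is proportional to
\[
K^{1-n/2}\Big(K-\frac12\sum_{x\in B}p_x^2\Big)_+^{m-1}.
\]
Its logarithmic derivative in $K$ is bounded by $n/K'$, and so is $1/\theta$. Regarding $\Pi h$ as a function of $(q,K)$, we conclude that $\|\partial_K\Pi h\|+\|\theta^{-1}\Pi h\|\le C\|h\|$. Since $K=E-U(q,a)$, \eqref{window} now gives
\[
\|k/\theta\|+\|\partial_Ek\|\le C\|h\|,\qquad\|\partial_ak\|\le C\sqrt n\,\|h\| .
\]
Let $\psi$ be the solution from Lemma \ref{elliptic}. Then
\begin{equation}\label{psib}
\|\nabla\psi\|+\|\nabla^2\psi\|+\|\theta^{1/2}\nabla\partial_E\psi\|+n^{-1/2}\|\theta^{1/2}\nabla\partial_a\psi\|\le C\|h\| .
\end{equation}

\emph{Step 3: the Hamiltonian flow.} Put $v=p\cdot\nabla\psi\in\cD$ and $A_\Lambda=\sum_{x\in\Lambda}X_x$. Since $A_\Lambda E=0$,
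\[
A_\Lambda v=p\cdot\nabla^2\psi\,p-\nabla U\cdot\nabla\psi,\qquad\Pi A_\Lambda v=\cG\psi=k .
\]
Consequently,
\begin{equation}\label{three}
\ell(k)=\ell(Av)-\sum_{|x|=2m+1}\ell(X_xv)-\ell(A_\Lambda v-\Pi A_\Lambda v).
\end{equation}
On the sphere $|p|^2=n\theta$, a linear form $p\cdot\xi$ has mean square $\theta|\xi|^2$, and a quadratic form with symmetric matrix $D$ has variance at most $2\theta^2|D|^2$. We combine these facts with \eqref{window} and \eqref{psib}.

By Lemma \ref{momenta}(b), the last term of \eqref{three} is at most $CM_n\|h\|$.

For $|x|=2m+1$ we have $X_xv=p_x\,(p\cdot\nabla\partial_a\psi+\partial_aU\;p\cdot\nabla\partial_E\psi)$, where $\partial_a$ is the derivative in the component $q_x$ of $a$. This function is odd in $p_x$ and has norm at most $C\sqrt n\,\|h\|$. Lemma \ref{momenta}(a) applies.

For the first term we use \eqref{ellA}. On bonds inside $\Lambda$, $Y_xv=p_{x+1}\partial_{q_x}\psi-p_x\partial_{q_{x+1}}\psi$. The norms of these functions sum to at most $C\sqrt n\,\|\theta^{1/2}\nabla\psi\|\le C\sqrt n\,\|h\|$. On the right boundary bond,
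\[
Y_{2m}v=p_{2m+1}\big(\partial_{q_{2m}}\psi+p_{2m}\;p\cdot\nabla\partial_E\psi\big),
\]
which has norm at most $C\sqrt n\,\|h\|$. The left boundary bond is the same. This proves \eqref{goal}.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{liouville}}
For a function $f$, let $f^+$ and $f^-$ be its even and odd parts under the reversal of all momenta. Reversing a single momentum preserves the circles generated by an adjacent $Y_x$. The Efron--Stein inequality for the signs of the momenta, the Poincar\'e inequality on the circle and \eqref{YF} therefore give
\begin{equation}\label{odd}
\|F^-\|^2\le C\sum\nolimits'\|\hat\om_x\|^2\le Cn .
\end{equation}

\emph{The cutoff.} On $L^2(\cF_B)$ consider the form
\[
\cN_r(f,g)\doteq\sum_{|x|\le m+1}t_x\la\partial_{q_x}f,\partial_{q_x}g\ra+\sum_{|x|\le m}t_x\la\partial_{p_x}f,\partial_{p_x}g\ra,\qquad t_x=e^{|x|-r},\quad r\in\RR .
\]
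Write $\cN_r[f]=\cN_r(f,f)$. The associated self-adjoint operator, also denoted by $\cN_r$, has $\cD_B$ as a core. Let $\cR_r=(1+\cN_r)^{-1}$. This operator commutes with momentum reversal. It nearly preserves functions of the sites well inside $[-r,r]$, and it nearly averages out the sites well outside. Since $\cN_r=e^{-r}\cN_0$, the spectral theorem gives
\begin{equation}\label{LP}
\int_\RR\cN_r[\cR_rf]\,dr\le\|f\|^2 .
\end{equation}

The marginal of $\mu$ on $\cF_B$ is uniformly log-concave. By Bochner's formula and integration by parts, $\|\,|z|\,\partial_zf\|$ is bounded by a multiple of the graph norm of $\cN_r$. (This multiple depends on $n$ and $r$, and it does not enter the estimates.) Hence $A_B$ and $Y_x$ are continuous in the graph norm. Thus \eqref{AF} and the two identities below, first checked on $\cD_B$, extend to the domain of $\cN_r$.

\emph{The commutator with $A_B$.} The field $A_B$ is antisymmetric, and
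\[
[\partial_{p_x},A_B]=\partial_{q_x},\qquad[\partial_{q_x},A_B]=-\sum_{y\in B}H_{xy}\partial_{p_y},\qquad H_{xy}\doteq\partial_{q_x}\partial_{q_y}H .
\]
It follows that
\[
\la\cN_rf,A_Bf\ra=\sum_{x\in B}t_x\la\partial_{p_x}f,\partial_{q_x}f\ra-\sum_{|x|\le m+1}\sum_{y\in B}t_x\la\partial_{q_x}f,H_{xy}\partial_{p_y}f\ra .
\]
Here $H_{xy}$ is bounded and vanishes for $|x-y|>1$, and neighboring weights differ by the factor $e$. Moreover $\partial_q$ preserves parity and $\partial_p$ reverses it, so only products of $f^+$ with $f^-$ survive. Put $f_r=\cR_rF$, so that $F=f_r+\cN_rf_r$. Then
\[
|\la F,A_Bf_r\ra|=|\la\cN_rf_r,A_Bf_r\ra|\le C\,\cN_r[\cR_rF^+]^{1/2}\,\cN_r[\cR_rF^-]^{1/2}.
\]
By \eqref{LP} and \eqref{odd},
\begin{equation}\label{cA}
\int_\RR|\la F,A_Bf_r\ra|\,dr\le C\|F^+\|\,\|F^-\|\le C\sqrt n\,\|F\| .
\end{equation}

\emph{The commutator with $Y_x$.} In the same way,
\[
\la\cN_rg,Y_xf\ra+\la\cN_rf,Y_xg\ra=(t_{x+1}-t_x)\big(\la\partial_{p_x}f,\partial_{p_{x+1}}g\ra+\la\partial_{p_{x+1}}f,\partial_{p_x}g\ra\big).
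\]
Take $f=f_r$ and $g=\cR_r\hat\om_x$. By \eqref{YF} and the antisymmetry of $Y_x$, the left side equals $\la\hat\om_x,Y_xf_r\ra-\la\hat\om_x,\cR_r\hat\om_x\ra$. The Cauchy--Schwarz inequality in $(x,r)$ and \eqref{LP} give
\begin{equation}\label{cY}
\int_\RR\sum\nolimits'\big|\la\hat\om_x,Y_xf_r\ra-\la\hat\om_x,\cR_r\hat\om_x\ra\big|\,dr\le C\|F\|\Big(\sum\nolimits'\|\hat\om_x\|^2\Big)^{1/2}\le C\sqrt n\,\|F\| .
\end{equation}

\emph{The Caccioppoli inequality.} Use \eqref{AF} with $g=f_r$ and $m/4\le r\le m/2$. We have $\|f_r\|\le\|F\|$ and $\|\nabla^\partial f_r\|^2\le e^{r-m}\cN_r[f_r]\le e^{-m/2}\|F\|^2$. Integrating in $r$ and applying \eqref{cA} and \eqref{cY}, we obtain
\begin{equation}\label{cacc}
\int_{m/4}^{m/2}\sum\nolimits'\la\hat\om_x,\cR_r\hat\om_x\ra\,dr\le C\sqrt n\,\|F\|=o(n^2).
\end{equation}

All terms on the left are nonnegative. Fix $\phi\in\cD$. By the variational formula for $\cR_r$,
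\[
\la\hat\om_x,\cR_r\hat\om_x\ra\ge2\la\chi\om_x,\tau_x\phi\ra-\|\phi\|^2-\cN_r[\tau_x\phi]=2\la\om_0,\phi\ra-\|\phi\|^2-o(1),
\]
uniformly in $|x|\le m/8$ and $r\ge m/4$. Here we used stationarity, the fact that $\mu(\chi=1)\to1$, and the bound $\cN_r[\tau_x\phi]\le C_\phi e^{-m/8}$. These pairs $(x,r)$ have total mass of order $n^2$ in \eqref{cacc}. Hence $2\la\om_0,\phi\ra\le\|\phi\|^2$. Letting $\phi\to\om_0$ in $L^2(\mu)$ gives $\om_0=0$. \qed

\section{Proof of Proposition \ref{linear}}\label{sec:GK}
In this section $\la\cdot,\cdot\ra_N$ and $\|\cdot\|_N$ refer to $L^2(\nu_{N,T})$. The diffusions generated by $\cL$ and $\cL^*=-A+\gamma S$ have smooth flows and conserve $H$. Their semigroups therefore preserve $C_c^\infty$, which is consequently a core for both.

\emph{A harmonic form.} Let $w=(\lambda-\cL^*)^{-1}J$. This function is shift invariant and has mean zero. The quantity under the limit in \eqref{GK} is $\Gamma/T^2$, where
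\[
\Gamma\doteq N^{-1}\la J,w\ra_N=-\la\iota_0,Y_0w\ra_N=\lambda N^{-1}\|w\|_N^2+\gamma\|Y_0w\|_N^2 .
\]
It follows that $0\le\Gamma\le\|\iota_0\|_N^2/\gamma\le CT^2/\gamma$.

Take any sequence with $N\to\infty$ and $\lambda\to0$. Along a subsequence, $\Gamma$ converges to some $\Gamma_\infty$, and there is $\tilde\om_0\in L^2(\mu_T)$ such that $\la Y_0w,\phi\ra_N\to\la\tilde\om_0,\phi\ra$ for all continuous local $\phi$ of polynomial growth. Put $\tilde\om_x=\tau_x\tilde\om_0$.

Suppose that $\sum_xY_x\phi_x=\cL g$ as in \eqref{harm}. Then
\[
\sum_x\la Y_xw,\phi_x\ra_N=-\la w,\cL g\ra_N=\la J,g\ra_N-\lambda\la w,g\ra_N .
\]
By the Poincar\'e inequality, $\sum_x\tau_xg$ has variance $O(N)$. Shift invariance then gives $\lambda|\la w,g\ra_N|\le C\lambda N^{-1/2}\|w\|_N\le C\sqrt\lambda$. Hence
\begin{equation}\label{tilde}
\sum_x\la\tilde\om_x,\phi_x\ra=\sum_x\la j_x,g\ra ,
\end{equation}
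where only finitely many terms are nonzero.

The sequence $-p_xp_{x+1}$ satisfies the same identity. Indeed, let $F_k=\sum_{|x|\le k}x\,e_x$ with $k$ large. Then $Y_xF_k=-p_xp_{x+1}$ whenever $\phi_x\ne0$, and by \eqref{cont},
\[
\sum_x\la Y_xF_k,\phi_x\ra=-\la\cL^*F_k,g\ra=\sum_x\la j_x,g\ra .
\]
The boundary terms vanish because the momenta near $\pm k$ are independent of $g$ and of $q$.

Thus $\om^*_x\doteq-p_xp_{x+1}-\tilde\om_x$ is harmonic. Shift invariance gives $\la Y_0w,p_0p_1\ra_N=\la w,p_0^2-p_1^2\ra_N=0$, and so
\[
\fg(\om^*)=T^2,\qquad\fj(\om^*)=-\Gamma_\infty .
\]
By Theorem \ref{liouville}, every harmonic form $\om$ equals $T^{-2}\fg(\om)\,\om^*$. In particular $\Gamma_\infty$ does not depend on the subsequence. This proves the existence of the limit \eqref{GK}, its bounds, and the formula for $\fj(\om)$.

\emph{Strict positivity.} If $\Gamma_\infty=0$, then $\tilde\om=0$. It therefore suffices to find one $g$ for which the right side of \eqref{tilde} is nonzero.

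Define $K,U,E,a$ as in Section \ref{sec:liou}, now for $\Lambda=\{0,1\}$. Let $\xi(q_0,q_1,E,a)\ge0$ be smooth with compact support in $\{E>U\}$, and put
\[
g=K^{-1}\big(p_0\,\partial_{q_1}\xi-p_1\,\partial_{q_0}\xi\big).
\]
The average of $(X_0+X_1)g$ over rotations of $(p_0,p_1)$ is $\operatorname{div}(\partial_{q_1}\xi,-\partial_{q_0}\xi)=0$. The functions $X_{-1}g$ and $X_2g$ are odd in $p_{-1}$ and $p_2$ respectively. By \eqref{Yinv}, $\cL g$ has the form $\sum_xY_x\phi_x$.

Given $(E,a)$, the pair $(q_0,q_1)$ is uniform on $\{U<E\}$. Integration by parts gives
\[
\sum_x\la j_x,g\ra=\mu_T\big(V''(q_1-q_0)\,\xi\big).
\]
If $V\not\equiv0$, this is positive for a suitable $\xi$. \qed

\section{Proof of Theorem \ref{limit}}\label{sec:limit}
By \eqref{mom} the measures $\fm_N$ are tight, and $\phi^2$ is uniformly integrable under them for every $\phi\in\cP$. By \eqref{sublin}, this includes $\phi=\iota_0$. Pass to a subsequence along which
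\[
\fm_N\to\fm=dt\,Q_t(d\rho)\,du\,\fm_{t,\rho,u}(d\eta).
\]
For a test function $\Psi$ and a local function $h$, set
\[
\ell_N(\Psi,h)\doteq N\int\Psi h\,d\fm_N=\EE\int\sum_x\Psi(t,\rho^N_t,x/N)\,\tau_xh\,dt .
\]

\subsection{Two Estimates}
By \eqref{macro}, $|Y_y\Psi|\le CN^{-2}|p_yp_{y+1}|$. We may therefore move $\Psi$ inside a derivative $Y$ in $\ell_N$ at a cost $O(1/N)$. For fixed $y$ and finitely many $\phi_i\in\cP$, \eqref{dir} then gives
\begin{equation}\label{e1}
\limsup_N\Big|\sum_i\ell_N(\Psi_i,Y_y\phi_i)\Big|\le C\Big\|\sum_i\Psi_i\phi_i\Big\|_{L^2(\fm)} .
\end{equation}

Next, if $g\in\cD$ and the time factor of $\Psi$ is in $C_c^\infty(0,t_*)$, then
\begin{equation}\label{e2}
\ell_N(\Psi,\cL g)\to0 .
\end{equation}
To see this, apply It\^o's formula to $N^{-2}\sum_x\Psi(t,\rho^N_t,x/N)\,\tau_xg$. One of the resulting terms is $\ell_N(\Psi,\cL g)$. By \eqref{macro} and \eqref{mom}, all the others are $O(1/N)$, except possibly finitely many of the form
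\[
\EE\int\frac1N\sum_y\nabla_NG_i(\tfrac yN)\,\Upsilon_i\,j_y\,dt,\qquad\Upsilon_i=\frac1N\sum_x\partial_i\Psi\;\tau_xg .
\]
Here $\Upsilon_i$ is bounded and $|Y_y\Upsilon_i|\le CN^{-1}(1+p_y^2+p_{y+1}^2)$. Write $\Upsilon_ij_y=Y_y(\Upsilon_i\iota_y)-\iota_yY_y\Upsilon_i$. By \eqref{dir} and \eqref{mom}, these terms are also $O(1/N)$.

\subsection{Local Equilibrium}
Since $e_0$ is uniformly integrable, $\rho(du)=e(u)du$ with $e(u)=\fm_{t,\rho,u}(e_0)$. By \eqref{mom}, $\int e^2d\fm<\infty$.

We identify $\fm_{t,\rho,u}$ by an argument in the manner of \cite{FFL}. For almost every $(t,\rho,u)$ this measure is shift invariant. By \eqref{e1} and \eqref{e2}, it annihilates $Y_yg$ and $Ag$ for all $g\in\cD$. In particular it is invariant under all rotations of finitely many momenta. The Schoenberg--Freedman theorem \cite[Chapter 1]{Ka} then shows that the momenta are i.i.d.\ $N(0,\Theta)$ conditionally on $q$ and on
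\[
\Theta=\lim_k\Theta_k,\qquad\Theta_k=\frac1k\sum_{y=1}^kp_y^2 .
\]
The relative entropy with respect to $\nu_{N,1}$ does not increase in time. By superadditivity, the law of $p_0$ under $\fm$ has finite entropy with respect to $N(0,1)$. Hence $\Theta>0$ almost surely.

Let $\phi(q)\in\cD$ and $\xi\in C_c^\infty(\RR)$. After removing a cutoff in $p_0$, we find that $A\big(p_0\,\phi(q)\,\xi(\Theta_k)\big)$ has mean zero. Discard the terms that are odd in a momentum and let $k\to\infty$. It follows that $\xi(\Theta)\,(\Theta\,\partial_{q_0}\phi-\phi\,\partial_{q_0}H)$ has mean zero. By \eqref{ibp}, the conditional law of $\eta$ given $\Theta$ is $\mu_\Theta$.

It remains to show that $\Theta$ is determined by $(t,\rho,u)$. Put
\[
\zeta_M(v)=\frac{v^2}{1+v^2/M},\qquad\bar\zeta_M(T)=\mu_T(\zeta_M(p_0)),\qquad\phi_M=Y_0^{-1}\big(\zeta_M(p_1)-\zeta_M(p_0)\big).
\]
The function $\phi_M$ is bounded, and $\bar\zeta_M$ is strictly increasing. Let $c_N(y)=\int e_0\,\zeta_1(p_y)\,d\fm_N$. For $1\le y\le N-2$ we have $Y_ye_0=0$, so \eqref{dir} and \eqref{mom} give
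\[
|c_N(y+1)-c_N(y)|=\Big|\int Y_y(e_0\,\tau_y\phi_1)\,d\fm_N\Big|\le C/N .
\]
Thus $c_N(1)$ is within $C\delta$ of the average of $c_N(y)$ over $1\le y\le\delta N$. As $N\to\infty$, these two quantities converge respectively to
\[
\int\epsilon(\Theta)\,\bar\zeta_1(\Theta)\,d\fm\qquad\text{and}\qquad\int\delta^{-1}\rho([u-\delta,u])\,\bar\zeta_1(\Theta)\,d\fm .
\]
Letting $\delta\to0$ gives $\int(\epsilon(\Theta)-e)\,\bar\zeta_1(\Theta)\,d\fm=0$.

Now $e$ is the conditional mean of $\epsilon(\Theta)$ given $(t,\rho,u)$. So the last integral is the average conditional covariance of two strictly increasing functions of $\Theta$. It can vanish only if $\epsilon(\Theta)=e$ almost surely. This proves (i).

\subsection{The Current}
By \eqref{e1}, the separability of $L^2(\fm)$ and the Riesz representation theorem, there are a further subsequence and functions $\om_y\in L^2(\fm)$ such that
\begin{equation}\label{omlim}
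\ell_N(\Psi,Y_y\phi)\to-\int\Psi\,\phi\,\om_y\,d\fm\qquad\text{for all $y$, all test functions $\Psi$ and all }\phi\in\cP .
\end{equation}
Shifting the summation variable in $\ell_N$ shows that $\om_y=\tau_y\om_0$.

If $\sum_yY_y\phi_y=\cL g$, then \eqref{e2} shows that $\sum_y\la\om_y,\phi_y\ra=0$ in $L^2(\mu_{T(u)})$ for almost every $(t,\rho,u)$. For each finite set of coordinates, the families $(\phi_y)$ of this kind form a separable set in the norm $\sup|\phi|/(1+|z|^2)$. A single null set therefore serves for all of them. Hence $\om(t,\rho,u,\cdot)$ is almost everywhere a harmonic form at temperature $T(u)$.

Apply \eqref{omlim} to $Y_0\phi_M=\zeta_M(p_1)-\zeta_M(p_0)$ and sum by parts. This gives
\[
\int\partial_u\Psi\;\bar\zeta_M(T)\,d\fm=\int\Psi\,\phi_M\,\om_0\,d\fm .
\]
As $M\to\infty$ we have $\bar\zeta_M(T)\uparrow T$ and $\phi_M\to p_0p_1$, with $|\phi_M|\le\pi(p_0^2+p_1^2)\in L^2(\fm)$. By dominated convergence, $\partial_uT=\fg(\om)\in L^1(\fm)$, which is (ii).

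Finally, \eqref{omlim} with $\phi=\iota_0$ gives $\ell_N(\Psi,j_0)\to\int\Psi\,\fj(\om)\,d\fm$. Part (iii) follows from Proposition \ref{linear}. \qed

\section{Entropy and Moment Bounds}\label{sec:ent}
\begin{proof}[Proof of Lemma \ref{apriori}]
Let $f_t$ be the density of $\eta(t)$ with respect to $\nu=\nu_{N,1}$. The field $A$ does not change the entropy, so
\[
\gamma N^2\int\sum_x\nu\Big(\frac{(Y_xf_t)^2}{f_t}\Big)\,dt\le R(P_N\|\nu)\le CN .
\]
Integration by parts and the Cauchy--Schwarz inequality give \eqref{dir}. The computation is classical when $f_0$ is smooth, positive and constant outside a compact set, since the semigroup preserves this class. In general, multiply $\phi_x$ by a cutoff in $H$ and approximate $f_0$ in $L^1(\nu)$ and in entropy.

We turn to \eqref{mom}. Put $k_x=p_x^2$ and $\bar k=N^{-1}\sum_xk_x\le2C_0$. Define $D_x$ by
\[
D_x-D_{x-1}=N^{-1}(k_x-\bar k),\qquad\sum_xD_x=0,
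\]
and let $\hat D_x=\frac12(D_{x-1}+D_{x+1})$. These functions are bounded uniformly in $N$, and
\[
Y_xD_x=2(N^{-1}-N^{-2})\,p_xp_{x+1},\qquad Y_x\hat D_x=-2N^{-2}\,p_xp_{x+1}.
\]
Summation by parts gives
\begin{align*}
N\sum_xY_x(p_xp_{x+1}\hat D_x)&=N\bar k^2-\Big(1+\frac2N\Big)\sum_xk_xk_{x+1},\\
N\sum_xY_x(p_xp_{x+1}D_x)&=N\bar k^2-\sum_xk_x^2+2\Big(1-\frac1N\Big)\sum_xk_xk_{x+1}.
\end{align*}
Let $Z=\EE\int\sum_xk_xk_{x+1}\,dt$, which is finite. The first identity and \eqref{dir} give $Z\le CN+C\sqrt{NZ}$, so $Z\le CN$. The second identity then gives $\EE\int\sum_xp_x^4\,dt\le CN$.

For the positions, \eqref{convex} implies $\sum_xq_x^3\,\partial_{q_x}H\ge c_0\sum_xq_x^4$. By Young's inequality,
\[
\cL\sum_xp_xq_x^3=\sum_x\big(3p_x^2q_x^2-2\gamma p_xq_x^3-q_x^3\,\partial_{q_x}H\big)\le C\sum_xp_x^4-\frac{c_0}2\sum_xq_x^4 .
\]
Also $|\sum_xp_xq_x^3|\le CH^2\le CN^2$. Since the generator is $N^2\cL$, It\^o's formula gives
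\[
\EE\int\sum_xq_x^4\,dt\le C\,\EE\int\sum_xp_x^4\,dt+C\le CN . \qedhere
\]
\end{proof}

\end{document}
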